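# The cohomological Hall algebra of a toric Calabi–Yau threefold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the localized equivariant cohomological Hall algebra (CoHA) of every consistent dimer model. It is generated in the unit dimension vectors, and it is isomorphic to the shuffle algebra defined by one wheel condition for each face. It is presented by the quadratic quiver Yangian relations and one family of Serre relations for each face. This includes the conifold and threefolds with compact divisors, such as local $\mathbb P^2$.

## 1. Introduction

### 1.1 Dimer models

A *dimer model* is a finite quiver $Q$, with vertex set $I$, which is the 1-skeleton of a cell decomposition of the 2-torus in which every face is bounded by an oriented cycle. Its potential $W$ is the sum of the clockwise faces minus the sum of the anticlockwise faces. Put $J=\mathbb CQ/(\partial W)$. We assume that $Q$ is *consistent*, meaning:

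1. every face has length at least 3 (the usual normalization);
2. the arrows can be given positive integer degrees so that all faces have the same degree;
3. paths in $J$ satisfy left and right cancellation.

The toric Calabi–Yau threefold of every lattice polygon is described by such a model [G, IU].

Let $\tilde Q$ be the universal cover, with deck group $L=\mathbb Z\epsilon_1\oplus\mathbb Z\epsilon_2$. Identify its vertex set with $I\times L$. An arrow $a:j\to j'$ lifts to arrows $(j,\xi)\to(j',\xi+t_a)$ for some $t_a\in L$. The torus $T$ with character lattice $L$ acts on $a$ with weight $-t_a$ and preserves $W$. Put $K=\mathbb Q(\epsilon_1,\epsilon_2)$.

### 1.2 Three algebras

**The CoHA.** For $d\in\mathbb N^I$, let $R_d$ be the space of representations of $Q$ and let $G_d=\prod_j GL_{d_j}$. We also write $W$ for the function $\operatorname{tr}W$. The localized CoHA of Kontsevich and Soibelman [KS] is
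$$H=\bigoplus_d H_d,\qquad H_d=H^*_{G_d\times T}\big(R_d,\{\operatorname{Re}W<0\}\big)\otimes_{\mathbb Q[\epsilon_1,\epsilon_2]}K .$$
This relative cohomology equals vanishing cycle cohomology (see §6). In the Hall product, the left factor corresponds to the subrepresentation.

**The shuffle algebra.** Variables carry colours in $I$. For $x$ of colour $j$ and $y$ of colour $j'$, put
$$\zeta(x,y)=\frac{\prod_{a:j\to j'}(y-x-t_a)}{(y-x)^{\delta_{jj'}}}.$$
Let $\Lambda_d$ be the ring of polynomials over $K$ in $d_j$ variables of each colour $j$, symmetric in each colour. The shuffle product on $\Lambda=\bigoplus\Lambda_d$ is
$$f*g=\sum f(X')\,g(X'')\prod_{x\in X',\,y\in X''}\zeta(x,y),$$
summed over the splittings $X'\sqcup X''$ of the variables with the appropriate sizes.

Take a face with arrows $a_r:j_{r-1}\to j_r$ ($r\in\mathbb Z/k$) and distinct variables $x_r$ of colours $j_r$. Put
$$\ell_r=x_r-x_{r-1}-t_{a_r},\qquad\text{so that}\quad \textstyle\sum_r\ell_r=0 .$$
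The locus $\ell_1=\dots=\ell_k=0$ is a *wheel*. Let $S_d\subset\Lambda_d$ be the ideal of polynomials vanishing on all wheels, and let $S=\bigoplus S_d$.

**The Yangian.** Take generators $e_{j,m}$ with $j\in I$ and $m\ge0$. For an ordered list $w=(x_1,\dots,x_n)$ of variables of colours $j_1,\dots,j_n$, define $[g]_w$ linearly in the polynomial $g$, and define $Z_w$, by
$$[x_1^{m_1}\cdots x_n^{m_n}]_w=e_{j_1,m_1}\cdots e_{j_n,m_n},\qquad Z_w=\prod_{r<s}\zeta(x_s,x_r).$$
Let $D$ be the product of the differences of all pairs of variables of equal colour, with a sign chosen independently of the ordering $w$. Then $DZ_w$ is a polynomial.

Let $Y$ be the $K$-algebra with these generators and the following relations, for all polynomials $h$. For any two variables $x,y$:
$$[hDZ_{(x,y)}]_{(x,y)}=[hDZ_{(y,x)}]_{(y,x)}.\tag{R1}$$
For any face, with $w_r=(x_{r-1},x_{r-2},\dots,x_{r+1},x_r)$:
$$\sum_{r\in\mathbb Z/k}\left[\frac{hDZ_{w_r}}{\prod_{s\ne r}\ell_s}\right]_{w_r}=0.\tag{R2}$$
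The fractions in (R2) are polynomials. Up to sign conventions, (R1) defines the positive half of the quiver Yangian of Li and Yamazaki [LY]. Relation (R2) is the rational form of Neguţ's face relation [N].

### 1.3 Main results

Forgetting the relative condition gives an algebra map $\Psi:H\to\Lambda$.

**Theorem A.** *For every consistent dimer model, the maps*
$$Y\xrightarrow{\ e_{j,m}\,\mapsto\, x^m\ }S\xleftarrow{\ \Psi\ }H$$
*are well-defined algebra isomorphisms. In particular, $H$ is generated in the unit dimension vectors, and $H_d$ is torsion-free over $\Lambda_d$.*

Fix $i\in I$. Let $\eta\in\Lambda_d$ be the product of the variables of colour $i$. Multiplication by $\eta$ is an algebra endomorphism $\sigma$, given on generators by $\sigma(e_{j,m})=e_{j,m+\delta_{ij}}$. Let $n_d$ be the number of molten crystals rooted at $i$ with dimension vector $d$ (§2).

**Theorem B.** *$H$ is a free right $\sigma(H)$-module with $n_d$ basis elements in degree $d$. In particular, the $Y$-module generated by a vector $|0\rangle$ subject only to $e_{j,m+\delta_{ij}}|0\rangle=0$ has character $\sum_d n_dq^d$.*

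### 1.4 Previous results and what is new

- For tripled quivers, embedding and generation theorems are due to Schiffmann–Vasserot and Davison [SV, D2]; see [JN] for a recent account. The dimer models of this kind are those of $\mathbb C^3$ and $\mathbb C^2/\mathbb Z_n\times\mathbb C$. Their CoHAs have been identified with halves of affine Yangians, even before localization [D3, J]; see also [DPSSV].
- For the generalized conifolds $xy=z^mw^n$, Rapčák–Soibelman–Yang–Zhao [RSYZ] study the spherical subalgebra, assuming a shuffle description. Varagnolo–Vasserot [VV] construct homomorphisms from super toroidal algebras and super Yangians to Hall algebras, and note that they lack a torsion-freeness theorem.
- Li–Yamazaki [LY, §4.4] ask for Serre relations, for a general toric threefold, that make the vacuum character equal to the crystal partition function.
- The best general result I know is Neguţ's [N], whose method is developed further in [NT]. For "shrubby" quivers he proves the trigonometric analogue of $Y\cong S$ and determines the K-theoretic Hall algebra *modulo torsion*. He leaves open whether the face relations suffice in the rational case.

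Theorem A answers Neguţ's rational question for all consistent dimer models. It also determines the localized CoHA itself, without passing to a spherical subalgebra or a torsion-free quotient. Theorem B answers the question of Li and Yamazaki. All statements are over $K$; we make no claim about integral forms or K-theory.

### 1.5 Method

We use the idea by which Peerenboom [P], building on Franzen–Reineke [FR], computed the CoHAs of weighted projective lines. Classes that vanish on a suitable open locus are Hall products, the open locus is small enough to compute, and a dimension count finishes the proof.

In [P] the open locus consists of the simple objects. Here it consists of the cyclic framed representations, as in Franzen's work without potential [F]. We count dimensions in the quotient by a left ideal, and find $n_d$ for each of $Y$, $S$ and $H$. A Nakayama argument then recovers the algebras.

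From now on we extend scalars to an algebraic closure $\mathbb K$ of $K$. It suffices to prove the theorems there.

## 2. Crystals

Paths are composed from right to left. Removing an arrow $a$ from its two faces leaves two paths $r_a^\pm$, called *broken wheels*. Two paths are equal in $J$ exactly when they are related by *moves* that exchange subpaths $r_a^+$ and $r_a^-$. The same terminology applies to $\tilde Q$.

We use two known consequences of consistency.

- [MR, §4] All face cycles at a vertex are equal, and they define a central element $\omega$. For vertices $u,v$ of $\tilde Q$ there is a path $p_{uv}$ such that the classes of paths from $u$ to $v$ are the distinct elements $\omega^mp_{uv}$, $m\ge0$.
- [D1] The algebra $J$ is 3-Calabi–Yau. In particular, $\operatorname{Ext}^1_J(M,P)\cong\operatorname{Ext}^2_J(P,M)^*=0$ for $M$ finite-dimensional and $P$ projective.

**Lemma 2.1.** *(a) $\tilde Q$ has no loops or parallel arrows. Each face of $\tilde Q$ is a simple cycle, and no other arrow joins two of its vertices.*

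*(b) The only paths equal to $r_a^+$ in $J$ are $r_a^+$ and $r_a^-$.*

*Proof.* (a) Broken wheels have length at least 2, so an arrow is equal to no other path. Hence an arrow $u\to v$ is $p_{uv}$, it has $u\neq v$, and it is the only path from $u$ to $v$ of degree less than $\deg\omega$. This excludes loops, parallel arrows and chords. A nontrivial cycle has degree at least $\deg\omega$, so a face cannot split into two cycles.

(b) Suppose that $r=r_a^\pm$ contains a broken wheel $r'=r^\pm_{a'}$. Rotate the face cycle $ar$ into the form $pr'$. Then $pr'=\omega=a'r'$, so $p$ is the single arrow $a'$. Since $p$ contains $a$, we get $a=a'$ and $r=r'$. So only one move applies to $r$. ∎

Fix $i\in I$ and put $o=(i,0)$. An *atom* is a class of paths in $\tilde Q$ starting at $o$. It lies *over* its endpoint. The atoms form a basis of the indecomposable projective $J$-module $P$ at $i$.

Write $b\le c$ if $c=pb$ for a path $p$. Call $b$ a *predecessor* of $c$ if $p$ is an arrow. The atoms over a vertex form a chain $c<\omega c<\omega^2c<\cdots$.

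A *crystal* is a finite lower set of atoms. It is determined by the multiset of vertices under its atoms, and we identify it with that multiset.

**Lemma 2.2.** *Let $a:v\to u$ be an arrow, $b$ an atom over $v$, and $c$ an atom over $u$. Then $ab\le c$ or $c<b$.*

*Proof.* If $ab>c$, then $ab=\omega c'=ar_a^+c'$ with $c'\ge c$. Hence $b=r_a^+c'>c$. ∎

For an atom $c$ over $u$, define a graph $\Gamma(c)$. Its vertices are the predecessors of $c$. Its edges are the atoms $g$ with $c=r_a^\pm g$ for some arrow $a$ leaving $u$. Such an edge joins the penultimate atoms on the two routes $r_a^+$ and $r_a^-$ from $g$ to $c$.

Incoming and outgoing arrows alternate around $u$. So $\Gamma(c)$ is a subgraph of the cycle whose vertices are the incoming arrows and whose edges are the outgoing arrows.

**Lemma 2.3.** *If $c$ is not the trivial path, $\Gamma(c)$ is nonempty and connected. It is the whole cycle if and only if $c$ is not the lowest atom over $u$.*

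*Proof.* Any two paths representing $c$ are related by moves, and a move that changes the last arrow gives an edge. This proves connectedness. If $c=\omega c'$, the atoms $g=ac'$ supply all edges.

Conversely, suppose that $c$ is lowest and all edges $g$ are present. In $P[\omega^{-1}]$ we have $a\omega^{-1}c=g\in P$ for each outgoing arrow $a$. So $P\oplus\mathbb C\omega^{-1}c$ is an extension of a one-dimensional module by $P$. It does not split, because $\omega$ is injective on it and zero on the quotient. This contradicts the Calabi–Yau property. ∎

For a crystal $E$ and a variable $x$ of colour $j$, the *charge function* of [LY] is
$$\psi_E(x)=x^{-\delta_{ij}}\prod_{b\in E}\frac{\zeta(x,x_b)}{\zeta(x_b,x)},$$
where $x_b\in L$ is the position of the vertex under $b$, with its colour.

**Lemma 2.4.** *Let $c\notin E$ lie over $u=(j,\xi)$, and suppose that $E\cup\{c\}$ is a crystal. Then $\psi_E$ has a pole of order exactly one at $\xi$.*

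*Proof.* Let $m_v$ be the number of atoms of $E$ over $v$. The order of the pole is
$$\delta_{u,o}+\sum_{v\to u}m_v-\sum_{u\to v}m_v=\delta_{u,o}+\sum_{c'\text{ over }u}\chi(c'),$$
where $\chi(c')$ is the number of vertices of $\Gamma(c')$ in $E$ minus the number of its edges in $E$.

If $c'>c$, all vertices and edges of $\Gamma(c')$ lie above $c$, so $\chi(c')=0$. If $c'\le c$, they all lie in $E$, so $\chi(c')$ is the Euler characteristic of $\Gamma(c')$. By Lemma 2.3 this is $1-\delta_{u,o}$ for the lowest atom and $0$ for the others. ∎

## 3. An upper bound from the relations

First, $S$ is a subalgebra of $\Lambda$. By Lemma 2.1(a), no denominator in $f*g$ vanishes identically on a wheel. In each summand, either the wheel lies in one factor, or one of its arrows goes from $X'$ to $X''$ and the corresponding $\zeta$ vanishes.

Under $e_{j,m}\mapsto x^m$, an element $[gZ_w]_w$ goes to the symmetrization of $g\prod_{x\ne y}\zeta(x,y)$, which does not depend on the ordering $w$. So (R1) holds in $S$, and (R2) holds because $\sum\ell_r=0$. We obtain a homomorphism $Y\to S$, written $\alpha\mapsto\bar\alpha$.

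Call a graded algebra $A=\bigoplus A_d$ with $A_0=\mathbb K$ *tautological* if it has the following structure.

- Each $A_d$ is a finitely generated $\Lambda_d$-module.
- The product is linear over $\Lambda_{d+d'}\subset\Lambda_d\otimes\Lambda_{d'}$.
- For each $c\in\mathbb K$, the module $A_d$ has a bijection that is semilinear for the translation $x\mapsto x+c$ of all variables.

Both $Y$ and $S$ are tautological, by multiplying and translating polynomials, and $Y\to S$ respects this structure. On any tautological algebra, multiplication by $\eta$ is an algebra endomorphism $\sigma$. Put
$$V(A)=A/A\sigma(A_+),\qquad A_+=\textstyle\bigoplus_{d\ne0}A_d .$$

Let $V=V(Y)$, and write $e_j(g)=[g]_{(x)}$ for $x$ of colour $j$.

**Local operators.** For each $\mathbf v\in V$ and $j\in I$ there is a polynomial $q_j\ne0$ with $e_j(q_j\mathbb K[x])\mathbf v=0$. Indeed, this is clear for $\mathbf v=1$. Suppose it holds for $\mathbf v$, and let $x,y$ have colours $j,j'$. The map $g\mapsto[g]_{(x,y)}\mathbf v$ kills all multiples of $q_{j'}(y)$. By (R1) it also kills all multiples of $q_j(x)DZ_{(x,y)}$. These generate an ideal of finite codimension, which contains a nonzero polynomial in $x$. So the claim holds for each $e_{j'}(g)\mathbf v$.

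Call elements $u=(j,\xi)$ of $I\times\mathbb K$ *sites*. By the Chinese remainder theorem, $e_j(g)$ acts on $V$ as a locally finite sum of operators $e_u(g)$, each depending only on the germ of $g$ at $\xi$. Likewise $[g]_w$ splits into local terms $[g]_{(u_1,\dots,u_n)}$. Since $h$ is arbitrary, (R1) and (R2) hold at each tuple of sites separately.

We get $V=\bigoplus V_\mu$, where $\mu$ runs over finite multisets of sites and $V_\mu$ is the corresponding generalized eigenspace of $\Lambda_d$. Write $e_uV_\nu$ for the span of all $e_u(g)V_\nu$. Then $V_\mu=\sum_ue_uV_{\mu-u}$ for $\mu\ne\emptyset$. For an atom $b$ over $u$ we also write $e_b=e_u$.

If $V_\nu$ and $V_{\nu+u}$ have dimension at most one, the sum of all variables acts on them by scalars. This gives $e_u((x-\xi)g)V_\nu=0$, that is,
$$e_u(g)=g(\xi)\,e_u(1)\quad\text{on }V_\nu.\tag{3.1}$$

**Proposition 3.1.** *$V_\mu=0$ unless $\mu$ is a crystal. For a crystal $E$ we have $\dim V_E\le1$, and $V_E=e_bV_{E-b}$ for every maximal atom $b\in E$.*

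*Proof.* We use induction on $n=|\mu|$. The cases $n\le1$ follow from the definition of $V$. Let $n\ge2$. For $|\nu|=n-2$, equation (3.1) holds, and (R1) has two consequences.

(a) *If $u\ne v$ and there is no arrow $v\to u$, then $e_ue_vV_\nu\subset e_ve_uV_\nu$.* Indeed, $DZ_{(x,y)}$ is a unit at $(u,v)$.

(b) *$e_ue_uV_\nu=0$.* Here $\theta=DZ_{(x,y)}$ is a unit at $(u,u)$, and (R1) gives $[h\theta]_{(u,u)}=0$ for symmetric $h$. By (3.1), multiples of $y-\xi$ also act by zero on $V_\nu$. Every $h(x,y)$ is congruent modulo $y-\xi$ to the symmetric germ $h(x+y-\xi,\xi)$.

*Case 1: $\mu$ is not a crystal.* Suppose that $e_uV_E\ne0$ with $E=\mu-u$. Then $E$ is a crystal.

Let $b$ be any maximal atom of $E$, lying over $v$. Then $e_ue_vV_{E-b}\neq0$, so $v\ne u$ by (b). If there were no arrow $v\to u$, then $E-b+u$ would be a crystal by (a). Its union with $E$ would then be the crystal $\mu$. So there is an arrow $a:v\to u$.

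Let $c$ be the lowest atom over $u$ outside $E$. Lemma 2.2 and the maximality of $b$ give $ab=c$. Thus every maximal atom of $E$ is a predecessor of $c$.

Since $\mu$ is not a crystal, some predecessor of $c$ lies outside $E$. By Lemma 2.3, some edge $g$ of $\Gamma(c)$ joins a predecessor in $E$ to one outside $E$. Let
$$g=g_1<g_2<\dots<g_k=c$$
be the atoms along the broken wheel for which $g_{k-1}\in E$.

Any atom of $E$ above $g$ lies on a path from $g$ to $c$ whose penultimate atom is maximal in $E$. By cancellation and Lemma 2.1(b), this path is the chosen broken wheel. Hence the atoms of $E$ above or equal to $g$ are exactly $g_1,\dots,g_{k-1}$. Removing them leaves a crystal $E_0$, and by induction
$$V_E=e_{g_{k-1}}\cdots e_{g_1}V_{E_0}.$$

Apply (R2) to $V_{E_0}$, with $x_s$ at the site of $g_s$. For $r\ne1$, the word $w_r$ acts first by $e_{g_r}$. The lowest atom over that site outside $E_0$ is $g_r$, and its predecessor $g_{r-1}$ is not in $E_0$. So these terms vanish by induction. In the remaining term, $w_1=(x_k,\dots,x_1)$, the coefficient $DZ_{w_1}/\prod_{s\ne1}\ell_s$ is a unit by Lemma 2.1(a). Therefore $e_uV_E=0$, a contradiction.

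*Case 2: $\mu$ is a crystal.* Then $V_\mu=\sum_ce_cV_{\mu-c}$, summed over the maximal atoms $c$.

Suppose that $b\ne c$ are both maximal, and put $\nu=\mu-b-c$. Their sites are distinct and, by Lemma 2.2, not adjacent. So (a) gives
$$e_cV_{\mu-c}=e_ce_bV_\nu=e_be_cV_\nu=e_bV_{\mu-b}.$$
Both coefficients in (R1) are units here. Applying (3.1) to each side of (R1) shows that the local term $[h]_{(c,b)}$ on $V_\nu$ depends only on the value of $h$. Thus $\dim V_\mu\le1$.

Suppose instead that $c$ is the only maximal atom. Choose $b$ maximal in $\mu-c$, so that $c=ab$ for an arrow $a$, and put $\nu=\mu-b-c$. Then $e_cV_\nu=0$ by induction. By (R1), $[h]_{(c,b)}V_\nu=0$ when $h$ is divisible by $x-y-t_a$. By (3.1), the same holds when $h$ is divisible by $y-x_b$. These two elements generate the maximal ideal, so again $\dim V_\mu\le1$. ∎

## 4. A lower bound from residues

We use a module version of the residue pairings of [E, N]. Put
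$$\mathcal M_d=\Big\{f\Big/\prod_xq(x)\ :\ f\in S_d,\ 0\ne q\in\mathbb K[x]\Big\},\qquad\mathcal M=\bigoplus_d\mathcal M_d,$$
where the product is over all variables.

Let $\operatorname{Res}_x$ be the sum of the residues at the points $x\in\mathbb K$, with the other variables treated as independent transcendentals. For $\Phi\in\mathcal M_d$, single out a variable $x$ of colour $j$ and set
$$e_j(g)\Phi=\operatorname{Res}_x\frac{g(x)\,\Phi}{\prod_{y\ne x}\zeta(x,y)} .$$
If $d_j=0$, set $e_j(g)\Phi=0$. The result lies in $\mathcal M$, because the Taylor coefficients in $x$ of an element of $S$ again satisfy the wheel conditions.

**Lemma 4.1.** *These operators make $\mathcal M$ a $Y$-module.*

*Proof.* For $w=(x_1,\dots,x_n)$, with $y$ running over the remaining variables,
$$[g]_w\Phi=\operatorname{Res}_{x_1}\cdots\operatorname{Res}_{x_n}\frac{g\,\Phi}{Z_w\prod_{r,y}\zeta(x_r,y)}.\tag{4.1}$$
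In both relations $Z_w$ cancels. Expand $hD\Phi/\prod\zeta(x_r,y)$ at $y=\infty$, and let $G$ be any coefficient. It lies in $\mathbb K(x_1)\otimes\dots\otimes\mathbb K(x_n)$. Residues of such a function commute, which proves (R1).

For (R2), translate the variables separately so that $\ell_s=x_s-x_{s-1}$. The wheel condition gives $G(x,\dots,x)=0$. So it suffices to prove
$$\sum_r\operatorname{Res}_{x_{r-1}}\cdots\operatorname{Res}_{x_{r+1}}\operatorname{Res}_{x_r}\frac{G}{\prod_{s\ne r}\ell_s}=\operatorname{Res}_xG(x,\dots,x)\tag{4.2}$$
for all products $G=\prod g_s(x_s)$.

We have $\operatorname{Res}_x\,g(x)/(x'-x)=g_-(x')$, where $g_-$ is the part of the expansion of $g$ at infinity with negative exponents. So the $r$-th term is the coefficient of $x^{-1}$ in
$$g_{r-1}\big(\cdots(g_{r+1}(g_r)_-)_-\cdots\big)_- .$$
Only finitely many Laurent coefficients matter, so we may take $g_s=x^{m_s}$. The $r$-th term is then $1$ if $\sum m_s=-1$ and all cyclic partial sums starting at $m_r$ are negative, and it is $0$ otherwise. By the cycle lemma [R], an integer sequence with sum $-1$ has exactly one such starting point. This proves (4.2). ∎

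The action has three further properties.

**(M1)** For $f\in S$, the element $f/\eta$ is killed by $\sigma(Y_+)$, since $x^{\delta_{ij}}f/\eta$ has no pole in a variable $x$ of colour $j$. So $\alpha(f/\eta)$ depends only on the class of $\alpha$ in $V$.

**(M2)** If $Y_+\Phi=0$, then $\Phi\in S$. Indeed, a pole along $x=\xi$ would be detected by a $g$ that isolates its leading coefficient. So $\Phi$ is a polynomial. It vanishes on wheels because $\prod q(x)$ is not identically zero on them.

**(M3)** For $g\in S$, define $\Phi*g\in\mathcal M$ by the shuffle formula. Then
$$\alpha(\Phi*g)=(\alpha\Phi)*g,\qquad (f*\sigma g)/\eta=(f/\eta)*g .$$
The second identity is clear. For the first, take $\alpha$ to be a generator. The summands in which the residue variable $x$ belongs to $g$ have no pole at any $x\in\mathbb K$. In the other summands, the factors $\zeta(x,y)$ with $y$ a variable of $g$ cancel.

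For $\alpha\in Y_d$ and $f\in S_d$, put $(\alpha,f)=\alpha(f/\eta)\in\mathbb K$. By (M1) and (M3), the formula $(\alpha,\bar\beta)$ defines a bilinear form on $V$. By (4.1), elements of $\Lambda_d$ can be moved from one argument to the other. Hence distinct spaces $V_E$ are orthogonal.

**Lemma 4.2.** *For every crystal $E$, this form is nonzero on $V_E$.*

*Proof.* For a list of sites, put
$$\rho_{u_1\dots u_n}(f)=\big(e_{u_n}(1)\cdots e_{u_1}(1)1,\ f\big)=\operatorname{Res}_{x_n=u_n}\cdots\operatorname{Res}_{x_1=u_1}\frac{f}{\eta\prod_{r<s}\zeta(x_r,x_s)} .$$
By Proposition 3.1, this vanishes unless every initial segment of the list is a crystal.

Order $E$ so that each $E_r=u_1+\dots+u_r$ is a crystal. Let $g$ be a polynomial in one variable of the colour of $u_n$. We claim that for $f'\in S$,
$$\rho_{u_1\dots u_n}(g*f')=\sum_r\operatorname{Res}_{x=u_r}\big(g\,\psi_{E_{r-1}}\big)\cdot\rho_{u_1\dots\widehat{u_r}\dots u_n}(f'),\tag{4.3}$$
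where $r$ runs over the indices of that colour.

To see this, take the summand of $g*f'$ in which $g$ has the variable $x_r$, of colour $j$. Its integrand is the integrand for $f'$, which does not involve $x_r$, multiplied by
$$g(x_r)\,x_r^{-\delta_{ij}}\prod_{s<r}\frac{\zeta(x_r,x_s)}{\zeta(x_s,x_r)}.$$
By (M1) and (3.1), the first $r-1$ residues simply evaluate this extra factor at $x_s=u_s$. This gives (4.3).

Choose $g$ with value $1$ at $u_n$ and value $0$ at the other sites of that colour in the list. By Lemma 2.4, the terms with $u_r\ne u_n$ vanish.

If $u_r=u_n$ with $r<n$, the shortened list has an initial segment with sum $E-2u_n$. This is not a crystal: it omits the top two atoms $c'$ and $\omega c'$ over $u_n$, but contains the atoms $ac'$ between them. So these terms vanish too.

Only $r=n$ remains, and its residue is nonzero by Lemma 2.4. By induction, $\rho_{u_1\dots u_n}$ is nonzero on the image of $Y$. ∎

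We can therefore choose homogeneous $\alpha_E\in Y$, whose class spans $V_E$, with $\alpha_\emptyset=1$ and $(\alpha_E,\bar\alpha_{E'})=\delta_{EE'}$.

**Proposition 4.3.** *Every $f\in S$ is uniquely a finite sum $\sum_E\bar\alpha_E*\sigma(g_E)$ with $g_E\in S$. In particular, the $\bar\alpha_E$ form a basis of $V(S)$.*

*Proof.* By (M3), for $|E'|\le|E|$,
$$\alpha_E\big((\bar\alpha_{E'}*\sigma g)/\eta\big)=\delta_{EE'}\,g.\tag{4.4}$$
Uniqueness follows by considering a largest $E$ with $g_E\ne0$.

For existence, let $f\ne0$. Let $Y_m$ be the part of $Y$ of total dimension $m$, and take $m$ maximal with $Y_m(f/\eta)\ne0$. For $|E|=m$, the element $g_E=\alpha_E(f/\eta)$ lies in $S$ by (M2). Put
$$f'=f-\sum_{|E|=m}\bar\alpha_E*\sigma(g_E).$$
By (4.4), (M1) and Proposition 3.1, we have $Y_m(f'/\eta)=0$. Either $f'=0$ or its value of $m$ is smaller, so we conclude by induction. ∎

## 5. From the quotient to the algebra

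**Lemma 5.1.** *Let $\pi:A\to S$ be a morphism of tautological algebras. Suppose that for every $i\in I$ there are homogeneous lifts $\beta_E\in A$ of the $\bar\alpha_E$ that span $V(A)$. Then $\pi$ is an isomorphism.*

*Proof.* Induction on dimension gives $A=\sum_E\beta_E\,\sigma(A)$.

Let $d\neq0$, assume that $\pi$ is bijective in smaller dimensions, and choose $i$ with $d_i>0$. Let $N$ and $C$ be the kernel and cokernel of $\pi$ in degree $d$.

In the expansion of Proposition 4.3, the terms with $E\ne\emptyset$ lie in the image of $\pi$. Hence $C=\eta C$.

If $\sum\beta_E\sigma(\gamma_E)\in N$, uniqueness in Proposition 4.3 gives $\pi(\gamma_E)=0$ for all $E$. So $\gamma_E=0$ for $E\ne\emptyset$, and $\gamma_\emptyset\in N$. Hence $N=\eta N$.

By Nakayama's lemma, the supports of the finitely generated $\Lambda_d$-modules $N$ and $C$ avoid $\{\eta=0\}$. These supports are invariant under translation, and every closed point of $\operatorname{Spec}\Lambda_d$ can be translated into $\{\eta=0\}$. So $N=C=0$. ∎

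Taking $A=Y$ and $\beta_E=\alpha_E$ proves that **$Y\to S$ is an isomorphism**.

## 6. The cohomological Hall algebra

### 6.1 Standard tools

For a smooth variety $X$ with an action of $G\times T$ and an invariant function $f$, write
$$H_{G\times T}(X,f)=H^*_{G\times T}(X,\{\operatorname{Re}f<0\})\otimes_{\mathbb Q[\epsilon_1,\epsilon_2]}\mathbb K .$$
This is cohomology with supports in the closed set $\{\operatorname{Re}f\ge0\}$. It therefore has pullbacks, proper pushforwards, external products and Gysin exact sequences. All of these commute with forgetting supports.

The Hall product is built from these operations, and for $W=0$ it is the shuffle product [KS, §2]. So forgetting supports gives the algebra map $\Psi:H\to\Lambda$.

The degrees of the arrows define a $\mathbb C^*$-action for which all our functions have positive weight. In particular, $\{\operatorname{Re}f<0\}$ retracts onto $f^{-1}(-1)$. We use three standard facts.

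**(T1) Thom–Sebastiani.** The external product
$$H_T(X,f)\otimes_{\mathbb K}H_{G\times T}(X',f')\to H_{G\times T}(X\times X',f+f')$$
is bijective. This is the Thom–Sebastiani theorem (see [KS, §4]) together with the Künneth spectral sequence over $H_T^*(\mathrm{pt})$, whose higher Tor terms vanish over $\mathbb K$.

**(T2) Localization.** Restriction gives $H_T(X,f)\cong H_T(X^T,f)$. Apply the localization theorem to $X$ and to $f^{-1}(-1)$.

**(T3) Contraction.** Suppose that $X$ is equivariantly proper over an affine variety contracted to a point by $\mathbb C^*$, and that $f$ is pulled back from that variety. Then $H^*(X,\{\operatorname{Re}f<0\})$ is the vanishing cycle cohomology of $f$. Indeed, the vanishing cycle complex is the restriction of $R\Gamma_{\{\operatorname{Re}f\ge0\}}\mathbb Q$ to $f^{-1}(0)$. Both complexes are $\mathbb R_{>0}$-equivariant, so both have the cohomology of their restriction to the central fibre.

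**Lemma 6.1.** *$H$ is tautological, and $\Psi$ is a surjective morphism of tautological algebras $H\to S$.*

*Proof.* The nonequivariant relative cohomology is finite-dimensional, so $H_d$ is finitely generated over $\Lambda_d$. Linearity of the product is the projection formula.

For translations, let an extra $\mathbb C^*$ act trivially on $R_d$. Scalars in $G_d$ also act trivially, so the automorphism $(g,\lambda)\mapsto(\lambda g,\lambda)$ of $G_d\times\mathbb C^*$ preserves the action. It induces a $\mathbb K[\tau]$-linear automorphism of $H_d[\tau]$, where $\tau$ is the new equivariant parameter. This automorphism is semilinear for $x\mapsto x+\tau$ and commutes with $\Psi$. Now specialize $\tau=c$.

To see that $\Psi(H)\subset S$, we use Yu Zhao's argument, as in [N]. Given a wheel, let $M$ be the representation in which $a_r$ sends the basis vector of $x_{r-1}$ to that of $x_r$, and all other matrix entries are zero. By Lemma 2.1(a), a face is determined by its boundary word, so only the given face contributes to $W(M)$. Rescale one entry so that $W(M)=-1$. The point $M$ is fixed by the subtorus with Lie algebra $\{\ell_1=\dots=\ell_k=0\}$. Relative classes restrict to zero at $M$, which is the wheel condition.

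Loops in $Q$ have $t_a\ne0$, so (T2) shows that $\Psi$ is bijective in each unit dimension vector. By §5, these degrees generate $S$. Hence $\Psi(H)=S$. ∎

### 6.2 The open locus

Let $X=R_d\times\mathbb C^{d_i}$ be the space of pairs $(M,z)$ with $z\in M_i$. Let $U_d\subset X$ be the open set where $z$ generates $M$. The group $G_d$ acts freely on $U_d$. The quotient $N_d$ is the noncommutative Hilbert scheme, which is smooth and projective over $R_d/\!/G_d$. Restriction gives
$$\operatorname{res}_d:H_d=H_{G_d\times T}(X,W)\longrightarrow H_T(N_d,W).$$

The next lemma rests on the fixed point description of [MR], which we reprove.

**Lemma 6.2.** $\dim_{\mathbb K}H_T(N_d,W)=n_d$.

*Proof.* The critical scheme of $W$ on $N_d$ parametrizes quotients of $P$. Its $T$-fixed subscheme is the critical scheme of $W$ on $N_d^T$. This parametrizes quotients of $P$ as a representation of $\tilde Q$, where $P_v=\mathbb C[\omega]p_{ov}$.

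Take a flat family of such quotients over a local Artinian $\mathbb C$-algebra $B$. Its kernel at $v$ is generated by a monic polynomial $f_v\in B[\omega]$, and $f_v=1$ for almost all $v$. For an arrow $a:v\to v'$, write $ap_{ov}=\omega^{m_a}p_{ov'}$. Then
$$q_a=\omega^{m_a}f_v/f_{v'}$$
is a monic polynomial. The product of the $q_a$ around a face is $\omega$, so each $q_a$ is $1$ or $\omega$. Since $\tilde Q$ is connected, every $f_v$ is a power of $\omega$.

Thus this critical scheme is reduced, and its points are the crystals. So $W$ has exactly $n_d$ critical points on $N_d^T$, all nondegenerate. Each contributes one dimension to vanishing cycle cohomology. Apply (T2) and (T3). ∎

**Proposition 6.3.** *The map $\operatorname{res}_d$ is surjective, and $\Psi$ induces an isomorphism $V(H)_d\to V(S)_d$.*

*Proof.* We use induction on $|d|$, the case $d=0$ being clear. We first show that
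$$\ker(\operatorname{res}_d)\subset H\sigma(H_+).\tag{6.1}$$

For $d=d'+d''$, let $X_{d'}\subset X$ be the locus where $z$ generates a subrepresentation of dimension vector $d'$. Let $X^{\ge m}$ be the open union of the $X_{d'}$ with $|d'|\ge m$. For $|d'|=m$, the $X_{d'}$ are disjoint smooth closed subvarieties of $X^{\ge m}$.

Modulo $G_d$, the stratum $X_{d'}$ is an affine fibration over $N_{d'}\times[R_{d''}/G_{d''}]$, and $W$ is the sum of the two potentials. So (T1) gives
$$H_{G_d\times T}(X_{d'},W)\cong H_T(N_{d'},W)\otimes H_{d''}.\tag{6.2}$$

Let $\tilde X_{d'}$ be the smooth variety of triples $(M,M',z)$, where $M'\subset M$ is a subrepresentation of dimension $d'$ containing $z$. It is proper over $X$. For $m=|d'|$, its part over $X^{\ge m}$ is isomorphic to $X_{d'}$.

The condition $z\in M'$ is the transverse vanishing of a section of the bundle $(M/M')_i$. The Euler class of this bundle is $\eta$ in the quotient variables. So the pushforward of $\alpha\boxtimes\beta$ from $\tilde X_{d'}$ to $X$ is $\alpha*\sigma(\beta)$. Consequently, the restriction of $\alpha*\sigma(\beta)$ to $X^{\ge m}$ is the Gysin image of $\operatorname{res}_{d'}(\alpha)\otimes\beta$.

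Suppose that $\gamma\in H_d$ vanishes on $X^{\ge m+1}$, where $m<|d|$. By the Gysin sequence, its restriction to $X^{\ge m}$ comes from the strata with $|d'|=m$. By (6.2) and the surjectivity of $\operatorname{res}_{d'}$, we can subtract an element of $H\sigma(H_+)$ so that $\gamma$ vanishes on $X^{\ge m}$. Descending from $m=|d|-1$ to $m=0$ proves (6.1).

Now Proposition 4.3, Lemma 6.1, inclusion (6.1) and Lemma 6.2 give, in turn,
$$n_d=\dim V(S)_d\le\dim V(H)_d\le\dim\operatorname{im}(\operatorname{res}_d)\le n_d .$$
Equality holds throughout, which proves both assertions. ∎

**Proof of Theorems A and B.** We proved $Y\cong S$ in §5. By Lemma 6.1, the $\bar\alpha_E$ have homogeneous lifts to $H$. By Proposition 6.3, these lifts span $V(H)$. This holds for every $i$, so Lemma 5.1 shows that $\Psi:H\to S$ is an isomorphism. This proves Theorem A. Theorem B now follows from Proposition 4.3. ∎
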